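\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbH}{{\mathbb H}}
\newcommand{\bbK}{{\mathbb K}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\def\cB{{\mathcal B}}\def\cC{{\mathcal C}}\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}\def\cN{{\mathcal N}}\def\cO{{\mathcal O}}
\def\cT{{\mathcal T}}\def\cU{{\mathcal U}}\def\cX{{\mathcal X}}
\def\cZ{{\mathcal Z}}
\def\fa{{\mathfrak a}}\def\fb{{\mathfrak b}}\def\fc{{\mathfrak c}}
\def\fq{{\mathfrak q}}
\def\sH{{\mathsf H}}\def\sI{{\mathsf I}}\def\sF{{\mathsf F}}
\def\sh{{\mathsf h}}
\def\be{{\mathbf e}}\def\bs{{\mathbf s}}\def\bv{{\mathbf v}}
\def\bw{{\mathbf w}}\def\by{{\mathbf y}}\def\bz{{\mathbf z}}
\def\btau{{\boldsymbol\tau}}\def\bzeta{{\boldsymbol\zeta}}
\def\Im{\operatorname{Im}}\def\st{\operatorname{st}}
\def\dist{\operatorname{dist}}\def\Herm{\operatorname{Herm}}
\def\la{\langle}\def\ra{\rangle}\def\eps{\varepsilon}\def\z{\zeta}

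\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem*{Theorem}{Theorem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\begin{document}

\title{Sharp Paley--Wiener theorems on symmetric Siegel domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Siegel domain, Paley--Wiener theorem, Bergman projection, decoupling}

\begin{abstract}
We determine all the exponents for which the weighted mixed-norm Bergman spaces of an irreducible symmetric Siegel domain satisfy a Paley--Wiener theorem. As a consequence we obtain the exact range of $L^p$-boundedness of the Bergman projection on every bounded symmetric domain. For tube domains this proves a conjecture of B\'ekoll\'e, Bonami, Garrig\'os and Ricci, previously known in rank two. For the other domains the proof rests on a new decoupling inequality for CR functions on a nilpotent group, whose critical exponent is larger than the Euclidean one.
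\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

The Fourier--Laplace transform maps $L^2(0,+\infty)$ onto the Hardy space of the upper half-plane. It also maps $L^2((0,+\infty),\xi^{-\nu}d\xi)$ onto the Bergman space with weight $(\Im z)^{\nu-1}$. Ogden and V\'agi \cite{OV} extended the first of these Paley--Wiener theorems to Siegel domains of type II. Arcozzi, Monguzzi, Peloso and Salvatori \cite{AMPS} extended the second to the Siegel upper half-space, and asked about $p\ne2$ and about other Siegel domains. When $p\neq2$ the weighted $L^2$ space has to be replaced by a Besov space, and in rank greater than one the theorem fails for some exponents. We find exactly when it holds, on every irreducible symmetric Siegel domain.

Such a domain has the form
$$
\cU=\{(\z,\omega)\in E\times V_\bbC:\ \Im\omega-\Phi(\z,\z)\in\Omega\}.
$$
Here $V$ is a simple Euclidean Jordan algebra with rank $r$, Peirce constant $a$, identity $\be$, determinant $\Delta$ and cone $\Omega$. The space $E$ has complex dimension $rb$, and $\Phi$ is an $\Omega$-positive hermitian map. The Siegel upper half-space is the case $r=1$, and tube domains are the case $b=0$. We set
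$$
\varrho=a(r-1)/2,
$$
so that $d^*h=\Delta(h)^{-\varrho-1}dh$ is the invariant measure on $\Omega$. The \v Silov boundary is the group $\cN=E\times V$ with product
$$
(\z,x)(\z_1,x_1)=(\z+\z_1,\,x+x_1+2\Im\Phi(\z,\z_1)).
$$
We write $F_h(\z,x)=F(\z,x+i\Phi(\z,\z)+ih)$, and $\|\cdot\|_p$ for the norm of $L^p(\cN)$.

\begin{definition}
For $1\le p,q<\infty$ and $\nu>\varrho$, the space $L^{p,q}_\nu$ is defined by the norm
$$
\|F\|_{L^{p,q}_\nu}=\Big(\int_\Omega\|F_h\|_p^q\,\Delta(h)^\nu\,d^*h\Big)^{1/q}.
$$
The \emph{weighted Bergman space} $A^{p,q}_\nu$ consists of its holomorphic elements. The unweighted case is $\nu=\varrho+1$.
\end{definition}

Let $\psi(D)$ denote the Fourier multiplier with symbol $\psi$ in the variable $x$. For a compact set $\Sigma\subset V$, let $\cO^p(\Sigma)$ be the space of CR functions in $L^p(\cN)$ with spectrum in $\Sigma$. This means that the Fourier transform of $f$ in $x$ is supported in $\Sigma$, and that the function $\cE f$ given by
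$$
(\cE f)_h=e^{-\la D,h\ra}f,\qquad h\in V,
$$
is entire. Fix a maximal $1$-separated set $\{\xi_j\}$ for the invariant distance of $\Omega$. Let $\Omega_j$ be the closed ball of radius $2$ about $\xi_j$, and let $\{\psi_j\}$ be a partition of unity subordinate to these balls, uniformly smooth in the invariant sense.

\begin{definition}
The \emph{Besov space} $\cB^{p,q}_\nu$ is the completion of $\bigcup_{\Sigma\subset\Omega}\cO^p(\Sigma)$ in the norm
$$
\|f\|_{\cB^{p,q}_\nu}=\Big(\sum_j\Delta(\xi_j)^{-\nu}\|\psi_j(D)f\|_p^q\Big)^{1/q}.
$$
\end{definition}

In this notation the Hilbert space theorem reads as follows.

\begin{Theorem}[\cite{AMPS} for $r=1$, \cite{CP1}]
For $\nu>\varrho$, the operator $\cE$ extends to an isomorphism of $\cB^{2,2}_\nu$ onto $A^{2,2}_\nu$, and
\begin{equation}\label{planch}
\la\cE f,\cE g\ra_{A^{2,2}_\nu}=c_\nu\,\la\Delta(D)^{-\nu}f,g\ra_{L^2(\cN)}.
\end{equation}
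\end{Theorem}

When $r=1$ the isomorphism persists for all $p$ and $q$, see \cite{RT,Fe,CP1}. From now on $r\ge2$. We define
$$
q_\nu=1+\frac\nu\varrho,\qquad p_*=2+\frac{2(1+b)}{\varrho},\qquad
\frac1{s_p}=\max\Big\{\frac1p,\ \frac12,\ 1-\frac{p_*}{2p}\Big\}.
$$

\begin{theorem}\label{T1}
Let $\nu>\varrho$ and $1\le p,q<\infty$. Then $\cE$ extends to an isomorphism of $\cB^{p,q}_\nu$ onto $A^{p,q}_\nu$ if and only if $q<s_p\,q_\nu$.
\end{theorem}

Let $P_\nu$ be the orthogonal projection of $L^{2,2}_\nu$ onto $A^{2,2}_\nu$.

\begin{theorem}\label{T2}
Let $\nu>\varrho$ and $1<p,q<\infty$. Then $P_\nu$ is bounded on $L^{p,q}_\nu$ if and only if $q<s_pq_\nu$ and $q'<s_{p'}q_\nu$. In particular, it is bounded on $L^{p,p}_\nu$ if and only if
$$
\max(p,p')<2+\frac{\nu+\min(\nu,b+1)}{\varrho}.
$$
\end{theorem}

Both results come from a decoupling inequality.

\begin{theorem}\label{T3}
Let $1\le p<\infty$, $s=s_p$ and $\eps>0$. For every finite family $f_j\in\cO^p(\Omega_j)$,
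$$
\Big\|\sum_jf_j\Big\|_p\le C_\eps\Big(\sum_je^{\eps\dist(\xi_j,\be)}\|f_j\|_p^s\Big)^{1/s}.
$$
\end{theorem}

We compare these statements with earlier work. For tube domains, following \cite{BB,BBPR}, B\'ekoll\'e, Bonami, Garrig\'os and Ricci \cite{BBGR} related the three problems. They proved that $q<s_pq_\nu$ is necessary and that $q<\min(p,p')q_\nu$ is sufficient. The conjecture that the necessary condition is sufficient goes back to their paper; see also \cite{BBGRS}. For tubes over Lorentz cones it follows from the decoupling theorem of Bourgain and Demeter \cite{BD}, as shown in \cite{BN,BGN}. Calzi and Peloso \cite{CP1,CP2} extended both conditions to homogeneous Siegel domains of type II. Estimates can also be transferred from a tube to the domains over the same cone \cite{BGN,CP2}, with no gain from $E$.

What is new here is the sufficiency. To our knowledge it was open for every domain of rank at least three, and for every domain of rank two that is not a tube. For instance, on the domain of symmetric $3\times3$ matrices the unweighted projection was known to be bounded for $4/3<p<4$, and the exact range is $5/4<p<5$. On the domain of $2\times3$ matrices, transference gives $5/4<p<5$, and the exact range is $6/5<p<6$.

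Section \ref{S2} collects the preliminaries. In Section \ref{S3} we prove a decoupling inequality for a paraboloid lying in $\partial\Omega$. When $b=0$ it is the theorem of \cite{BD}, so a reader interested only in tubes may skip its proof. Theorems \ref{T3}, \ref{T1} and \ref{T2} are proved in Sections \ref{S4}, \ref{S5} and \ref{S6}. The last section also treats bounded domains.

\section{Preliminaries}\label{S2}

\subsection{The domains}
We refer to \cite{FK} and \cite[Ch.~V]{Sa}. The inner product of $V$ is the trace form, and $P$ is the quadratic representation. There is a unital representation $\phi$ of $V$ by self-adjoint operators on $E$ with $\la\xi,\Phi(\z,\z_1)\ra=\la\phi(\xi)\z,\z_1\ra$. Every element of the identity component $G$ of the linear group of $\Omega$ lifts to an automorphism of $\cN$ and of $\cU$.

Fix a primitive idempotent $c$ and put $\be'=\be-c$. The Peirce decompositions are
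$$
V=V'\oplus T\oplus\bbR c,\qquad E=W\oplus Z,\qquad Z=\phi(c)E.
$$
Here $d:=\dim T=2\varrho$ and $\dim_\bbR Z=2b$, so that $p_*/2-1=(2+2b)/d$. We write the points of $\cN$ as $(w,z,x',y,\tau)$, with $x=x'+y+\tau c$. Commutators of two elements of $W$ lie in $V'$, and those of two elements of $Z$ lie in $\bbR c$. The mixed commutator $[w,z]=4\Im\Phi(w,z)$ lies in $T$.

For $t\in T$ put $tz=\phi(t)z\in W$. The Frobenius transformations \cite[\S VI.3]{FK} give a group of automorphisms $n_t$, with $n_tn_{t_1}=n_{t+t_1}$ and
$$
n_t(w,z,x',y,\tau)=(w+tz,\ z,\ x'+O(|t||y|+|t|^2|\tau|),\ y+\tau t,\ \tau).
$$
For $\xi'\in V'$, the vector $n_t^*(\xi'+sc)$ has components $\xi'$ in $V'$ and $2t\xi'$ in $T$. Moreover $n_t^*\be'=\be'+t+\frac12|t|^2c$.

By the classification, if $E\neq0$ there are three cases.
\begin{itemize}
\item[(I)] $V=\Herm_r(\bbC)$, and $E$ is the space of complex $r\times b$ matrices.
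\item[(II)] $V=\Herm_r(\bbH)$, $E=\bbH^r$ and $b=2$.
\item[(III)] $r=2$, $a=6$, $b=4$, and $\phi$ is a spin representation.
\end{itemize}
In (I) and (II) let $\bbK=\bbC$ and $\bbK=\bbH$, respectively. Then $T=\bbK^{r-1}$ consists of columns, and $Z=\bbK^\beta$ of rows, with $\beta=2b/a$. Up to a non-zero real constant,
\begin{equation}\label{br1}
[vz,\eta]=v\,(z\,i\,\eta^*),\qquad v\in T,\quad z,\eta\in Z.
\end{equation}
In (III) we have $W=Z=\bbC^4$, and $v\in T$ acts by a skew-symmetric matrix $M_v$ with $M_v^*M_v=\frac12|v|^2$. The antilinear map $J_v\eta=\overline{M_v\eta}$ satisfies $J_v^2=-\frac12|v|^2$ and $J_v\eta\perp\eta$. For $\eta\ne0$ the space $\{M_y\eta:y\in T\}$ has real dimension $6$, so it is the complex hyperplane $\bar\eta^\perp$. Hence $[w,\eta]=0$ exactly when $w\in\bbC\bar\eta$. Therefore, for $v,\eta\neq0$,
\begin{equation}\label{br2}
\ker\big(z\mapsto[vz,\eta]\big)=\bbC J_v\eta .
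\end{equation}

\subsection{CR functions}\label{CR}
The spaces $\cO^p(\Sigma)$ are preserved by left translations and by smooth multipliers $\psi(D)$. The group $G$ permutes them, acting on spectra by transposition. We use two facts from \cite[Chs.~3 and 4]{CP1}.

First, $A^{2,2}_\nu\cap A^{p,q}_\nu$ is dense in $A^{p,q}_\nu$. Second, for real $\psi\in C_c^\infty(\Omega)$ and a suitable constant $C$, the function
$$
k_\psi(\z,x)=C\int_\Omega\psi(\xi)\,e^{i\la\xi,x\ra-\la\xi,\Phi(\z,\z)\ra}\Delta(\xi)^b\,d\xi
$$
is Schwartz. The operator $f\mapsto f*k_\psi$ is self-adjoint, maps $L^p$ into $\cO^p(\operatorname{supp}\psi)$, and equals $\psi(D)$ on CR functions. The norm $\|k_\psi\|_1$ does not change when $\psi$ is moved by $G$.

\subsection{Coarse dimension}
Our counting arguments use Hrushovski's coarse pseudo-finite dimension \cite{Hr}. A self-contained account is in \cite[\S2.1]{BaBr}.

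Fix a non-principal ultrapower, indexed by the integers, of the superstructure over $\bbR$, and an infinite integer $R$ in it. \emph{Definable} refers to the language formed by $\in$ and by countably many constants, which name $R$ and the other fixed data. In particular, cardinalities are definable. The \emph{type} of a tuple $\fa$ over a tuple $\fb$ is the family of $\fb$-definable sets containing $\fa$. A tuple with the same type is a \emph{copy} of $\fa$ over $\fb$.

The ultrapower is saturated: a countable family of internal sets with the finite intersection property has a common point. So every ultrafilter of $\fb$-definable sets is a type, and a copy of a tuple extends to a copy of any longer tuple. Vectors and linear maps of finite norm, and subspaces, have a standard part, denoted by $\st$. It depends only on their type.

If $\fa$ lies in a definable set with $R^{O(1)}$ elements, put
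$$
\sH(\fa|\fb)=\inf\{\st\log_R\#\Xi:\ \Xi\ni\fa\text{ is $\fb$-definable}\}.
$$
We use the following properties.
\begin{itemize}
\item[(H1)] $\sH(\fa|\fb)\ge0$ depends only on the type of $(\fa,\fb)$, and $\sH(\fa|\fb,\fc)\le\sH(\fa|\fb)$.
\item[(H2)] $\sH(\fa,\fc|\fb)=\sH(\fa|\fb,\fc)+\sH(\fc|\fb)$.
\item[(H3)] For every $\fc$ there is a copy $\fa'$ of $\fa$ over $\fb$ which is \emph{independent} of $\fc$ over $\fb$, that is, $\sH(\fa'|\fb,\fc)=\sH(\fa'|\fb)$.
\end{itemize}
Thus $\sH$ obeys the Shannon inequalities for entropy. We put $\sI(\fa;\fc|\fb)=\sH(\fa|\fb)-\sH(\fa|\fb,\fc)$, and we say that $\fb$ \emph{determines} $\fa$ if $\sH(\fa|\fb)=0$. If $\fc'$ is a part of $\fc$, and $(\fa,\fb,\fc')$ determines $\fa'$ and $\fb'$, then the chain rule gives
\begin{equation}\label{drop}
0\le\sH(\fa'|\fb',\fb,\fc')-\sH(\fa'|\fb',\fb,\fc)\le\sI(\fa;\fc|\fb).
\end{equation}

Inside $\sH$ and $\sI$, boldface vectors and their linear images are rounded to a unit lattice. For a $\fb$-definable subspace $T'$ we set
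$$
\sF_{T'}(\bv|\fb)=\sH(\bv\,|\,\bv\bmod T',\ \fb).
$$
If $\st T_1\cap\st T_2=0$, then $\bv\bmod T_1$ and $\bv\bmod T_2$ together determine $\bv$. Conditioning first on $\bv\bmod T_1$, we get
\begin{equation}\label{super}
\sF_{T_1\oplus T_2}(\bv|\fb)\ge\sF_{T_1}(\bv|\fb)+\sF_{T_2}(\bv|\fb).
\end{equation}

\section{Decoupling for the paraboloid}\label{S3}

\begin{thm}\label{model}
Let $2\le p\le p_*$, $C_0\ge1$ and $\eps>0$. For $0<\delta\le1$, let $\Theta$ be a $\delta$-separated subset of the ball of radius $C_0$ in $T$, and put
$$
\Sigma_\theta=\{n_t^*(\xi'+sc):\ |t-\theta|\le C_0\delta,\ |\xi'-\be'|\le C_0\delta^2,\ |s|\le C_0\delta^2\}.
$$
Then, for $f_\theta\in\cO^p(\Sigma_\theta)$ and $f=\sum_{\theta\in\Theta}f_\theta$,
$$
\|f\|_p\le C\delta^{-\eps}\Big(\sum_\theta\|f_\theta\|_p^2\Big)^{1/2}.
$$
\end{thm}

Freezing $\z$ and $x'$, one obtains this from \cite{BD} for $p\le2+4/d$. That is the whole statement when $b=0$.

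The plan of the proof is as follows. Each $|f_\theta|$ is essentially constant on the translates of a plate which is long in the variables $y$, $\tau$ and $z$. We must show that the set where $f$ is large is sparse inside these plates. Orthogonality gives sparseness in $y$. Comparing plates with different directions transfers it from $y$ to $\tau$, and also from $w$ to $z$. The missing link, from $y$ to $w$, is the commutator $[w,z]$. This last step is in the spirit of the high entropy method of Einsiedler and Katok \cite{EK}.

\subsection{Boxes}
Fix a large integer $N$ and put $S=N^{3N+1}$. Let $\delta=R^{-S}$ with $R$ an integer, and let $\Theta=\delta\bbZ^d\cap[0,1)^d$. We shall prove that for large $R$ the best constant is at most $R^{C_1S/N}$, where $C_1$ depends only on $\cU$. The general case reduces to this one by enlarging $C_0$ and using the maps $n_t$. Constants $C$ may depend on $N$ and $C_0$, but not on $R$. The implied constants in estimates for $\sH$ depend only on $\cU$.

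For $t\in\Theta$ and $0\le m\le S$, put $t_m=R^{-m}\lfloor R^mt\rfloor$ and $f_{t,m}=\sum_{\theta_m=t_m}f_\theta$. We use the boxes
$$
B_t(s_1,s_2,s_3,s_4)=n_t^{-1}\{|w|\le R^{s_1},\,|z|\le R^{s_2},\,|y|\le R^{s_3},\,|\tau|\le R^{s_4},\,|x'|\le R^{2S}\},
$$
with integer exponents satisfying $0\le s_1,s_2\le S$, $s_1+s_2\le s_3\le2S$ and $2s_2\le s_4\le2S$. Let $\lambda B$ be the image of $B$ under $(\z,x)\mapsto(\lambda\z,\lambda^2x)$. Then $BB^{-1}\subset CB$. Up to a bounded dilation, $B_t$ depends only on $t_m$, where $m=\max(0,s_2-s_1,s_4-s_3)$.

The \emph{plate} at level $m$ is $K_{t,m}=B_{t_m}(0,m,m,2m)$. Put $|h|_{t,m}=\inf\{\lambda:h\in\lambda K_{t,m}\}$ and $\kappa=2\dim\cN$, and define
$$
\|F\|_{t,m,g}=\sup_{h\in\cN}|F(gh)|\,(1+|h|_{t,m})^{-\kappa(S+1-m)}.
$$
This seminorm changes by a bounded factor when $g$ moves in $g\,CK_{t,m}$.

\begin{lem}\label{bessel}
\begin{itemize}
\item[(i)] $\int_\cN\|f_\theta\|_{\theta,S,g}^p\,dg\le C\|f_\theta\|_p^p$.
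\item[(ii)] Fix $t_m$ and a subspace $T'\subset T$. Let $\Xi$ be a set of possible values of $t_{m+1}$. Assume that each ball of radius $R^{-m-1}$ in $T'$ contains the orthogonal projections of at most $C$ points of $\Xi$. Put $F_\Xi=\sum_{\theta\in\Xi}f_{\theta,m+1}$ and $\hat y=n_{t_m}^{-1}y$. Then the mean of $\|F_\Xi\|_{t,m,g\hat y}^2$ over $\{y\in T':|y|\le CR^{m+1}\}$ is at most $C\sum_{\theta\in\Xi}\|f_{\theta,m+1}\|_{\theta,m+1,g}^2$.
\end{itemize}
\end{lem}

\begin{proof}
Let $F$ be a sum of functions $f_\theta$ with $\theta_m=t_m$. We claim that, for every $M$,
$$
|F(g)|^2\le\frac{C_M}{|K_{t,m}|}\int|F(gh)|^2(1+|h|_{t,m})^{-M}dh.
$$
After a translation and an automorphism, we may assume that $g=0$, $m=0$, and that the spectrum lies in $\{|\xi|\le C,\ |\xi'-\be'|\le CR^{-2S}\}$. For bounded $k\in V$, the function $(\cE F)_k$ is then the convolution of $F$ in $x$ with a Schwartz kernel adapted to the plate. So the claim follows from the mean value inequality for $\cE F$ on the unit ball. Consequently
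\begin{equation}\label{peetre}
\|F\|_{t,m,g}^2\le\frac C{|K_{t,m}|}\int|F(gh)|^2(1+|h|_{t,m})^{-2\kappa(S+1-m)}dh,
\end{equation}
and (i) follows by Minkowski's inequality.

The element $\hat y$ is central. The spectrum of $y\mapsto f_{\theta,m+1}(gh\hat y)$, $y\in T'$, lies within $CR^{-m-1}$ of the projection of $\theta-t_m$. Hence these functions are almost orthogonal with respect to a band-limited Schwartz majorant of the ball $|y|\le CR^{m+1}$. Insert this in \eqref{peetre}, and bound $|f_{\theta,m+1}(gh\hat y)|$ by means of $\|f_{\theta,m+1}\|_{\theta,m+1,g}$. Since $|h|_{\theta,m+1}\le C|h|_{t,m}$, the integrable factor $(1+|h|_{t,m})^{-2\kappa}$ is left over. This gives (ii).
\end{proof}

Suppose that the bound $R^{C_1S/N}$ fails along a sequence $R\to\infty$. Let $B=B_0(S,S,2S,2S)$, and let $\cX$ be a maximal $K_{0,0}$-separated subset of $B$. Cover $\cN$ by translates of $B$. By Lemma \ref{bessel}(i) and Minkowski's inequality, after translating and normalizing we have
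\begin{equation}\label{bad}
\sum_{X\in\cX}\|f\|_{0,0,X}^p=1,\qquad
\sum_\theta\Big(\frac1{|K_{0,0}|}\int_{CB}\|f_\theta\|^p_{\theta,S,g}\,dg\Big)^{2/p}\le CR^{-2C_1S/N}.
\end{equation}

For each box, partition $\cX$ into \emph{cells}, each with a base point. Every cell is to lie in a left translate of a bounded dilate of the box, and every left translate of the box is to meet boundedly many cells. We let the partition depend only on the truncation $t_m$ on which the box depends.

We now pass to the ultrapower. Given $X\in\cX$ and $t\in\Theta$, we denote by $[s_1,s_2,s_3,s_4]$ the cell of $X$ for the box $B_t(s_1,s_2,s_3,s_4)$. We abbreviate
$$
K(m,u)=[u,m+u,m+2u,2m+2u],\qquad K(m)=K(m,0).
$$
These cells depend only on $X$ and $t_m$, and so does $Q_m=[0,m,m+1,2m]$.

The \emph{coordinates of $X$ in a cell} with base point $X_0$ are those of $n_t(X_0^{-1}X)$, with $t$ truncated as needed. The following rules hold once the relevant digits of $t$ are given, and are immediate from the group law.
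\begin{itemize}
\item A cell determines the cell for any larger box.
\item Two cells determine the cell for the intersection of their boxes.
\item Given a cell, the cell obtained by lowering one exponent to $s$ carries the same information as the corresponding coordinate in units of $R^s$. A change of base point shifts this coordinate by a known vector, up to a bounded error.
\end{itemize}

\subsection{A typical point and a typical direction}
To a pair $(X,t)$ and an interval $[i,j]$ of levels we attach two standard real subspaces.

The space $\cT[i,j]\subset T$ is spanned by the vectors $\st\frac{t'-t}{|t'-t|}$. Here $(X',t')$ is a copy of $(X,t)$ such that, for some $m$ with $i\le m<j$ and some finite $C$,
$$
t'_m=t_m,\qquad R^{m+1}|t'-t|\text{ is infinite},\qquad X^{-1}X'\in CB_t(0,m,m+1,2m).
$$
The space $\cZ[i,j]\subset Z$ is spanned by the vectors $\st\frac\eta{|\eta|}$ with $\eta=z(X')-z(X)$. Here $(X',t)$ is a copy of $(X,t)$ such that, for some finite $C$,
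$$
R^{-i}|\eta|\text{ is infinite},\qquad X^{-1}X'\in CK_{t,j}.
$$
Both spaces increase with the interval and depend only on the type of $(X,t)$. Saturation gives two consequences.
\begin{itemize}
\item[(T)] There is a $(Q_m,t_m)$-definable set containing $t_{m+1}$ in which every difference longer than $CR^{-m-1}$ makes an angle at most $\pi/4$ with $\cT[m,m+1]$.
\item[(Z)] Let $\Lambda$ be a linear map on $Z$ of finite norm, with $\st\Lambda$ injective on $\cZ[i,j]$. Let $\bz=R^{-i}z(X)$. Then $(K(j),t,\Lambda,\Lambda\bz)$ determines $\bz$.
\end{itemize}
Indeed, if (T) failed, two copies of $t_{m+1}$ over $(Q_m,t_m)$ would differ by an infinite multiple of $R^{-m-1}$, in a direction with standard part outside $\cT[m,m+1]$. Extending them to copies of $(X,t)$ contradicts the definition. In the same way, $X$ lies in a $(K(j),t)$-definable set in which the differences of $z$ longer than $CR^i$ make an arbitrarily small standard angle with $\cZ[i,j]$. This gives (Z).

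\begin{lem}\label{choice}
There is a pair $(X,t)$ for which the numbers
$$
\alpha_m=\st\log_R\|f_{t,m}\|_{t,m,X},\qquad
\Gamma_m=2(\alpha_m-\alpha_{m+1})-\sH(t_{m+1}|X,t_m)
$$
are finite and have the following properties.
\begin{itemize}
\item[(i)] $p\alpha_0+\sH(X)\ge0$.
\item[(ii)] Let $\by$ be the $y$-coordinate of $X$ in $Q_m$, in units of $R^m$. For every subspace $T'$ with $\st T'\supset\cT[m,m+1]$,
$$
\sF_{T'}(\by|Q_m,t_m,T')\le\dim T'-\Gamma_m.
$$
In particular, $\Gamma_m\le\dim\cT[m,m+1]\le d$.
\end{itemize}
\end{lem}

\begin{proof}
The definable subsets of $\cX$ whose contribution to the first sum in \eqref{bad} is infinitesimal form a proper ideal. Choose $X$ outside all of them. For every $\eps>0$, $X$ lies in a definable set of at most $R^{\sH(X)+\eps}$ points on which the seminorm is at most $R^{\alpha_0+\eps}$. This proves (i).

Suppose that $t_m$ has been chosen, and let $\fq=(Q_m,t_m)$. Call a $\fq$-definable set $\Xi$ \emph{light} if $\|F_{\Xi'}\|_{t,m,X}/\|f_{t,m}\|_{t,m,X}$ is infinitesimal for every $\fq$-definable $\Xi'\subset\Xi$. By the triangle inequality, the light sets form a proper ideal. Choose $t_{m+1}$ outside all of them and, by (H3), independent of $X$ over $\fq$. Then $\alpha_{m+1}\ge\alpha_m-d$, while \eqref{bad} bounds $\alpha_{m+1}$ from above.

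Once all of $t$ is chosen, we prove (ii). Given $\eps>0$, take a $\fq$-definable set $\Xi\ni t_{m+1}$ as in (T). Shrinking it, we may assume that $\#\Xi\le R^{\sH(t_{m+1}|X,t_m)+\eps}$, and that
$$
\|f_{\theta,m+1}\|_{\theta,m+1,g}\le R^{\alpha_{m+1}+\eps}\qquad(\theta\in\Xi,\ g\in Q_m).
$$
Since $\Xi$ is not light, some $\fq$-definable $\Xi'\subset\Xi$ has $\|F_{\Xi'}\|_{t,m,X}\ge R^{\alpha_m-\eps}$. By (T), Lemma \ref{bessel}(ii) applies to $\Xi'$ and $T'$. Consider the points of $Q_m$ that satisfy the last inequality and have a given value of $\by\bmod T'$. By Chebyshev's inequality they produce at most $R^{\dim T'-\Gamma_m+6\eps}$ values of $\by$. These values form a definable set, and (ii) follows.
\end{proof}

We fix this pair and set
$$
\gamma=\frac1S\sum_m\Gamma_m,\qquad \iota=\frac1S\sI(X;t),\qquad
\lambda=d+2+2b-\frac1S\sH(X|K(S),t)\ge0.
$$
By the definition of $\sH$, there are at least $R^{\sH(t)-\eps}$ values of $\theta$ for which $\|f_\theta\|_{\theta,S,g}\ge R^{\alpha_S-\eps}$ on at least $R^{\sH(K(S)|t)-\eps}$ cells. So \eqref{bad} gives
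$$
2\alpha_S+\sH(t)+\tfrac2p\big(\sH(K(S)|t)+S(d+2+2b)\big)\le-2C_1S/N.
$$
We also have $2(\alpha_0-\alpha_S)=S\gamma+\sH(t)-S\iota$ and $\sH(X)=S\iota+\sH(X|t)$. With Lemma \ref{choice}(i), this yields
\begin{equation}\label{goal}
\lambda\le\gamma+\Big(\frac p2-1\Big)(\gamma-\iota)-\frac{pC_1}N .
\end{equation}
In particular $0\le\gamma\le d$, and clearly $0\le\iota\le d$. We shall contradict \eqref{goal}.

\subsection{Averaging over the scales}
The mean over $m$ of $\dim\cT[m,m+L]+\dim\cZ[m,m+L]$ is bounded and increases with $L$. (Intervals are cut off at $0$ and $S$.) So there is an $L=N^{3k}$, with $0\le k<N$, for which this mean grows by $O(1/N)$ when $L$ is replaced by $N^3L$. Put
$$
A=NL,\qquad U=NA.
$$
Then, for all but a proportion $O(1/N)$ of the levels $m$,
\begin{equation}\label{span}
\begin{split}
\cT[m,m+L]&=\cT[m-10U,m+10U],\\
\cZ[m,m+L]&=\cZ[m-10U,m+10U].
\end{split}
\end{equation}

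We let $(m,u)$ range over $U\le m\le S-10U$ and $U\le u<2U$, and we always write $j=m+u$. For functions of $(m,u)$, the notation $P_1\preceq P_2$ means that the mean of $(P_1-P_2)_+$ is $O(A/N)$. For example, $L\preceq0$.

We pass from $K(j)$ to $K(j+A)$ in three steps, and put
\begin{align*}
\sh^y_j&=\sH\big(K(j)\,\big|\,[0,j,j+A,2j],\,t\big),\\
\sh^\tau_j&=\sH\big([0,j,j+A,2j]\,\big|\,[0,j,j+A,2j+2A],\,t\big),\\
\sh^z_j&=\sH\big([0,j,j+A,2j+2A]\,\big|\,K(j+A),\,t\big).
\end{align*}
By the chain rule,
\begin{equation}\label{three}
\lambda A=\operatorname{mean}\big[(dA-\sh^y_j)+(2A-\sh^\tau_j)+(2bA-\sh^z_j)\big]+O(A/N),
\end{equation}
and the three terms are non-negative.

Let $Y^0=[0,s_2,\ell+A',s_4]$ with $s_2\le\ell$ and $s_4\le2\ell$. Let $\by$ be the $y$-coordinate in $Y^0$, in units of $R^\ell$. Reveal $\by$ one scale at a time. The pair $(Y^0,t)$ and the coordinate $y$ in units of $R^{i+1}$ determine $Q_i$. So Lemma \ref{choice}(ii) gives
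\begin{equation}\label{thin}
\sF_{T'}(\by|Y^0,t,T')\le A'\dim T'-\sum_{\ell\le i<\ell+A'}\Gamma_i
\end{equation}
whenever $\st T'\supset\cT[\ell,\ell+A']$. Taking $T'=T$, we obtain
\begin{equation}\label{ypart}
\operatorname{mean}(dA-\sh^y_j)\ge A\gamma-O(A/N).
\end{equation}

We need a version of \eqref{thin} for cells that are thick in $w$, with fewer digits of $t$ given. The price is the term $\iota$.

\begin{lem}\label{fat}
Let $A'\in\{A,2A\}$, $U\le u\le3U$ and $2u\le\ell\le S-A'$. Put
$$
Y=[u,\ell-u,\ell+A',2\ell-2u+2A],\qquad\mu=\ell-2u+2A+A'.
$$
Let $\by$ be the $y$-coordinate in $Y$, in units of $R^\ell$. There are numbers $\Gamma^*(\ell,u,A')\le\sum_{\ell\le i<\ell+A'}\Gamma_i$, with mean over $\ell$ at least $A'(\gamma-\iota)-O(A/N)$, such that
$$
\sF_{T'}(\by|Y,t_{\mu'},\pi)\le A'\dim T'-\Gamma^*(\ell,u,A')+\sI(\pi;X,t\,|\,Y,t_{\mu'}).
$$
This holds for every $\mu'\ge\mu$, every tuple $\pi$, and every $(t_{\mu'},\pi)$-definable $T'$ with $\st T'\supset\cT[\ell,\ell+A']$.
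\end{lem}

\begin{proof}
A superscript $0$ on a cell will mean that its first exponent is replaced by $0$. Put
$$
D_\ell=\sI(\by;Y^0,t\,|\,Y,t_\mu),\qquad \Gamma^*(\ell,u,A')=\sum_{\ell\le i<\ell+A'}\Gamma_i-D_\ell.
$$
By \eqref{drop}, adding $(Y^0,t)$ to the conditions lowers the left-hand side by at most
$$
\sH(\by|Y,t_{\mu'},\pi)-\sH(\by|Y^0,t,\pi)\le D_\ell+\sI(\pi;X,t\,|\,Y,t_{\mu'}).
$$
So the inequality follows from \eqref{thin}.

It remains to estimate the mean of $D_\ell$. Let $M_\ell=[u,\ell-u,\ell,2\ell-2u+2A]$, a cell which depends only on $X$ and $t_{\mu-A'}$. Put
$$
\Psi(\ell)=\sH(X|M_\ell,t_{\mu-A'})-\sH(X|M^0_\ell,t)\ge0.
$$
The cell $Y$ lies between $M_\ell$ and $M_{\ell+A'}$. Given $t$, the cell $Y^0$ carries the same information as $(Y,M^0_{\ell+A'})$. Therefore
\begin{align*}
D_\ell&\le\sH(M_\ell|M_{\ell+A'},t_\mu)-\sH(M^0_\ell|M^0_{\ell+A'},t)\\
&=\Psi(\ell+A')-\Psi(\ell)+\sI(X;t_\mu|M_\ell,t_{\mu-A'})\\
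&\le\Psi(\ell+A')-\Psi(\ell)+\sI(X;t_\mu|t_{\mu-A'}).
\end{align*}
Also $\Psi(\ell)=O(U)$ for $\ell\ge S-A'$. Hence the sum of $D_\ell$ along a progression of step $A'$ is at most $S\iota+O(U)$.
\end{proof}

Since $\Gamma^*\le dA'$, the lower bound for the mean survives the removal of $O(U)$ values of $\ell$.

\subsection{Comparison of two directions}\label{aux}
Write $\bar t=t_{m+4A}$. We choose two families of auxiliary points.

For each $m$, take copies $(X^i,t^i)$ as in the definition of $\cT:=\cT[m,m+L]$, whose directions form a basis of $\cT$. Put $\pi=(\bar t^{\,i})_i$, and write
$$
\bar t^{\,i}-\bar t=R^{-m}\rho_iv_i,\qquad|v_i|=1,\qquad R^{-L}\le\rho_i\le C.
$$
For each $j$, take points $X'_l$ as in the definition of $\cZ:=\cZ[j+A,j+A+L]$, whose directions form a basis of $\cZ$. Let $\eta_l$ be $z(X'_l)-z(X)$, rounded to a lattice of step $R^j$. Put $\eta=(\eta_l)_l$ and $\hat\eta_l=\eta_l/|\eta_l|$. Then $R^{j+A}\le|\eta_l|\le CR^{j+A+L}$, and $\sH(\eta)=O(A)$.

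For fixed $m$ the cells $K(m,u)$ are nested, and $\sH(\bar t,\pi|t_m)=O(A)$. A telescoping sum in $u$ therefore shows that the following quantity has mean $O(A^2/U)$:
\begin{equation}\label{free1}
\sI\big(\bar t,\pi;K(m,u)\,\big|\,K(m,u+2A),t_m\big)\preceq0.
\end{equation}

Now, for each $(m,u)$, replace the family $(X^i,t^i)_i$ by a copy over $(K(m,u),\bar t)$ which is independent of $(X,t,(X'_l)_l)$. This changes neither \eqref{free1} nor the standard parts of the $v_i$. Each $(X^i,t^i)$ is still a copy of $(X,t)$, and the cells $K(m,u)$ of $X$ and of $X^i$ still determine each other. In addition we now have
\begin{equation}\label{free2}
\sI\big(\pi;X,t,(X'_l)_l\,\big|\,K(m,u+2A),\bar t\big)\preceq0.
\end{equation}

In the next two lemmas we may assume that \eqref{span} holds at the levels $m$ and $j+A$. Indeed, the other pairs $(m,u)$ form a proportion $O(1/N)$, and the assertions always hold with error $O(A)$.

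\begin{lem}\label{taupart}
$\Gamma^*(j+u,u,2A)\preceq d\,(2A-\sh^\tau_j)$.
\end{lem}

\begin{proof}
The cell in Lemma \ref{fat} is $Y=[u,j,j+u+2A,2j+2A]$. It depends only on $X$ and $t_m$. Let $\by$ and $\btau$ be the coordinates in $Y$, computed with $n_{\bar t}$, in units of $R^{j+u}$ and $R^{2j}$. Define $\by^i$ in the same way with $\bar t^{\,i}$. Then
$$
\by^i=\by+\rho_i\btau v_i.
$$
Adding $([0,j,j+A,2j+2A],t)$ to the conditions shows that $\sH(\btau|\by,Y,\bar t)\ge\sh_j^\tau$. The same is true of the copy $(X^i,t^i)$, so $\sH(\btau|\by^i,Y,\bar t^{\,i})\ge\sh_j^\tau$. Since $\by^i$ determines $\by\bmod\bbR v_i$, the estimates \eqref{drop} and \eqref{free1} give
$$
\sF_{\bbR v_i}(\by|Y,\bar t,\pi)\ge\sH(\btau|\by^i,Y,\bar t,\pi)-O(L)\succeq\sh^\tau_j.
$$
Let $T'$ be the span of the $v_i$. By \eqref{super}, Lemma \ref{fat} and \eqref{free2},
$$
\sh_j^\tau\dim T'\preceq2A\dim T'-\Gamma^*(j+u,u,2A).
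$$
Since $\dim T'\le d$, the lemma follows.
\end{proof}

\subsection{The commutator}

\begin{lem}\label{zpart}
If $b>0$, then $\Gamma^*(j+u+A,u+A,A)\preceq\dfrac d{2b}\,(2bA-\sh^z_j)$.
\end{lem}

\begin{proof}
Denote the left-hand side by $\Gamma^*$, and put $K=K(m,u+A)$. Let $\bw$ and $\bz$ be the coordinates in $K$, computed with $n_{\bar t}$, in units of $R^u$ and $R^j$. Define $\bw^i$ in the same way with $\bar t^{\,i}$, so that
\begin{equation}\label{wi}
\bw^i=\bw+\rho_iv_i\bz.
\end{equation}
Let $\bzeta$ be the pair of these two coordinates computed with $n_{t_m}$. Finally, put
$$
Y^-=[u+A,j,j+u+A,2j+2A].
$$
This cell lies between $K(m-A,u+A)$ and $K$.

\smallskip
\emph{Step 1: $\bw$ is almost independent of the other data.} We claim that
\begin{equation}\label{free3}
\sI(\bw;Y^-,\eta,\pi\,|\,K,\bar t)\preceq0.
\end{equation}
By the chain rule, the left-hand side is a sum of three non-negative terms.

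For the first term, put $\Upsilon(m,u)=\sH(\bw|K,\bar t)$. Given $K(m-A,u+A)$ and $\bar t$, the vectors $\bw$ attached to $(m,u)$ and to $(m-A,u)$ determine each other. Hence
\begin{multline*}
\sI(\bw;Y^-|K,\bar t)\le\Upsilon(m,u)-\Upsilon(m-A,u)\\
+\sI\big(\bar t;K(m-A,u)\,\big|\,K(m-A,u+A),t_{m+3A}\big).
\end{multline*}
The difference telescopes in $m$. The last term telescopes in $u$, as in \eqref{free1}. So the mean is $O(A/N)$.

For the second term, fix $j$ and let $u$ vary, with $m=j-u$. Write $\fb_u=(Y^-,\bar t)$. Then $\fb_{u-A}$ determines $\fb_u$ and $\bw$, so
$$
\sI(\bw;\eta|Y^-,\bar t)\le\sH(\eta|\fb_u)-\sH(\eta|\fb_{u-A}).
$$
Since $\eta$ depends only on $j$, the mean is $O(A^2/U)$.

The third term is $\sI(\bw;\pi|Y^-,\eta,\bar t)$, which is controlled by \eqref{free2}. This proves \eqref{free3}.

\smallskip
\emph{Step 2: from $y$ to $w$.} We use the coordinates given by $n_{\bar t}$. Let $X_0$ be the base point of $Y^-$ and write $X=X_0k$. The $w$-coordinate $w(k)$ of $k$ is $R^u\bw$ plus a vector determined by $(Y^-,\bar t)$.

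Regard $\eta_l$ as an element of $\cN$. Since $X^{-1}X'_l\in CK_{t,j+A+L}$, we have $X'_l=X\eta_lk'$, with $k'$ in the box of $Y^-$ dilated by $R^{O(L)}$. Moving $\eta_l$ past $k$ gives
$$
X'_l=X_0\,\eta_l\,[w(k),\eta_l]\,k'',
$$
with $k''$ in a dilate of the same kind.

Let $Y_l$ be the cell $[u+A,j,j+u+2A,2j+2A]$ of $X'_l$. Let $\by_l$ be the $y$-coordinate of $X'_l$ in $Y_l$, in units of $R^{j+u+A}$. By the last formula, $(Y^-,\bar t,\eta)$ leaves $R^{O(L)}$ possibilities for $Y_l$. Moreover, $\by_l$ equals $R^{-j-A}|\eta_l|\,[\bw,\hat\eta_l]$ plus a known vector, up to an error of size $R^{O(L)}$. Thus, for every $(\bar t,\pi)$-definable subspace $T'$,
$$
\sF_{T'}([\bw,\hat\eta_l]\,|\,Y^-,\bar t,\pi,\eta)\le\sF_{T'}(\by_l|Y_l,\bar t,\pi)+O(L).
$$
Apply Lemma \ref{fat} to the copy $(X'_l,t)$, using \eqref{free2}. Then remove $Y^-$ by means of \eqref{free3}. With $\fa=(K,\bar t,\pi,\eta)$, we obtain
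\begin{equation}\label{upper}
\sF_{T'}([\bw,\hat\eta_l]\,|\,\fa)\preceq A\dim T'-\Gamma^*\qquad\text{if }\st T'\supset\cT.
\end{equation}

Now replace $\eta$ by a copy over $(\bw,K,\bar t,\pi)$ which is independent of $\bzeta$. This preserves \eqref{upper} and the standard parts of the $\hat\eta_l$. By \eqref{free1} and \eqref{free3}, we then have
\begin{equation}\label{free4}
\sI(\bzeta;\fa\,|\,K,t_m)\preceq0.
\end{equation}

\smallskip
\emph{Step 3: from $w$ to $z$.} Put
$$
\Lambda_{il}z=[v_iz,\hat\eta_l],\qquad\varphi_{il}=\sH(\Lambda_{il}\bz\,|\,\bw^i,\fa).
$$
Let $T_i$ be an $\fa$-definable subspace containing the image of $\Lambda_{il}$. By \eqref{wi}, $\bw^i$ determines $[\bw,\hat\eta_l]\bmod T_i$, and so
\begin{equation}\label{lower}
\sF_{T_i}([\bw,\hat\eta_l]\,|\,\fa)\ge\varphi_{il}-O(L).
\end{equation}

Next, let $\Lambda$ be an $\fa$-definable linear map of finite norm, with $\st\Lambda$ injective on $\cZ$. We claim that
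\begin{equation}\label{inj}
\sH(\Lambda\bz\,|\,\bw^i,\fa)\succeq\sh^z_j.
\end{equation}
To see this, replace $(X^i,t^i)$ by a copy over $(\bzeta,K,\bar t^{\,i})$ which is independent of $\fa$. By \eqref{free4}, $\sI(\fa;X^i,t^i|K,\bar t^{\,i})\preceq0$. Let $K^i$ be the cell $K(j+A)$ of the pair $(X^i,t^i)$. Then $(K^i,t^i)$ determines $K$ and $\bw^i$. Also $\cZ\supset\cZ[j,j+A]$ by \eqref{span}. So (Z) and \eqref{drop} give
$$
\sH(\Lambda\bz|\bw^i,\fa)\ge\sH(\Lambda\bz|K^i,t^i,\fa)=\sH(\bz|K^i,t^i,\fa)\succeq\sH(\bz|K^i,t^i)=\sh^z_j.
$$

\smallskip
\emph{Step 4: linear algebra.} By Lemma \ref{choice} and \eqref{span}, $\Gamma^*\le A\dim\cT$. By (Z), $\sh^z_j\le A\dim\cZ$. So the lemma holds if $\cT=0$ or $\cZ=0$, and we exclude these cases.

Consider (I) and (II). Choose $k\le r-1$ of the $v_i$ whose standard parts form a basis of the $\bbK$-span of $\cT$. For these, put $T_i=v_i\bbK$ and $T'=\bigoplus T_i$. Choose $\beta$ of the $\hat\eta_l$, with repetitions allowed, whose standard parts generate the $\bbK$-span of $\cZ$.

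By \eqref{br1} and the positivity of the hermitian product, the standard part of $z\mapsto(\Lambda_{il}z)_l$ is injective on $\cZ$. Hence \eqref{inj} gives $\sum_l\varphi_{il}\succeq\sh^z_j$ for each $i$. By \eqref{lower}, \eqref{super} and \eqref{upper},
$$
k\,\sh^z_j\preceq\sum_l\sF_{T'}([\bw,\hat\eta_l]\,|\,\fa)\preceq\beta(akA-\Gamma^*).
$$
Since $a\beta=2b$ and $k/\beta\le d/(2b)$, the lemma follows.

In case (III) we must show that $\Gamma^*\preceq6A-\frac34\sh^z_j$. Taking $T_i=T'=T$ in \eqref{upper} and \eqref{lower}, we have $\Gamma^*\preceq6A-\varphi_{il}$ for all $i$ and $l$. Let $\hat\cZ$ be the complex span of $\cZ$.

Suppose that $\st(J_{v_i}\hat\eta_l)\notin\hat\cZ$ for some $i$ and $l$. Then $\st\Lambda_{il}$ is injective on $\cZ$, by \eqref{br2}. So $\varphi_{il}\succeq\sh^z_j$, which is enough.

Otherwise $\hat\cZ$ is invariant under $J_v$ for all $v\in\cT$, so its complex dimension is $4$ or $2$. If it is $4$, choose four of the $\hat\eta_l$ whose standard parts form a complex basis. In the basis $(J_{v_1}\hat\eta_l)_l$, the vector $\Lambda_{1l}\bz$ determines all the coordinates of $\bz$ except the $l$-th. Han's inequality and \eqref{inj} give
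$$
\sum_{l=1}^4\varphi_{1l}\ge3\,\sH(\bz|\bw^1,\fa)\succeq3\,\sh^z_j,
$$
which is again enough.

If the dimension is $2$, then $\sh^z_j\le4A$. Fix $0\neq z_0\in\hat\cZ$. The map $v\mapsto J_vz_0$ embeds $\cT$ in the complex line $\hat\cZ\cap z_0^\perp$, so $\dim\cT\le2$. Hence $\Gamma^*\le2A\le6A-\frac34\sh^z_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
Insert \eqref{ypart} and Lemmas \ref{taupart} and \ref{zpart} in \eqref{three}, and use the lower bound for the mean of $\Gamma^*$. Since the last two terms in \eqref{three} are non-negative, we get
$$
\lambda\ge\gamma+\frac{2+2b}d\,(\gamma-\iota)_+-O(1/N).
$$
Now $0\le p/2-1\le(2+2b)/d$. So this contradicts \eqref{goal} if $C_1$ is large enough in terms of $\cU$.
\end{proof}

\section{Decoupling for the cone}\label{S4}

We first let $\xi'$ vary, by the rescaling argument of Pramanik and Seeger \cite{PS}, which was also used in \cite{BD}.

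\begin{prop}\label{cone}
Theorem \ref{model} remains true if the condition $|\xi'-\be'|\le C_0\delta^2$ is replaced by $C_0^{-1}\be'\le\xi'\le C_0\be'$.
\end{prop}

\begin{proof}
Fix a large integer $M$. We may assume that $\delta=\rho^M$, with $1/\rho$ an integer. A smooth partition of unity in $\xi'$ reduces us to the case $|\xi'-\xi'_0|\le\rho^2$, at the cost of a factor $C\rho^{-2\dim V'}$. The map $P(\xi_0'^{\,-1/2}+c)$ acts on $t$ by a bounded invertible linear map, so we may assume that $\xi_0'=\be'$.

Let $\theta$ range over a cube of side $\rho^l$ with corner $\theta_0$, where $l<M$. The map $P(\be'+\rho^{-l}c)\,n^*_{-\theta_0}$ replaces $(t,\xi',s)$ by $(\rho^{-l}(t-\theta_0),\xi',\rho^{-2l}s)$. So Theorem \ref{model} at scale $\rho$ decouples the cube into subcubes of side $\rho^{l+1}$. After $M$ steps the total constant is $C\delta^{-\eps-2\dim V'/M}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
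We prove the theorem uniformly over all $1$-separated sets, and for balls $\Omega_j$ of any fixed radius.

Let first $2\le p\le p_*$. Sort the $\xi_j$ by the dyadic sizes of their eigenvalues. By the Cauchy--Schwarz inequality, it suffices to treat a family whose eigenvalues are comparable to fixed numbers $\lambda_1\ge\dots\ge\lambda_r$, and to prove $\ell^2$ decoupling for it with constant $C_\eps(\lambda_1/\lambda_r)^\eps$. After a dilation, $\lambda_1=\dots=\lambda_k=1$ for some $k\ge1$. We use descending induction on $k$. If $k=r$, there are boundedly many terms.

Let $k<r$ and $\delta^2=\lambda_{k+1}$. Split the family into boundedly many parts. In each part we may assume that the spectral idempotents of the $k$ largest eigenvalues are close to $\be'=c_1+\dots+c_k$, where $c_1,\dots,c_r$ is a fixed Jordan frame. By \cite[\S VI.3]{FK}, every $\xi\in\Omega$ has a unique expression
$$
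\xi=\mathsf n_v(\xi'+\xi''),\qquad\xi'\in V(\be',1),\quad v\in V(\be',\tfrac12),\quad\xi''\in V(\be',0),
$$
where $\mathsf n_v$ is the Frobenius transformation relative to $\be'$.

For $\xi=\xi_j$, the element $\xi'$ is comparable to $\be'$ and $v$ is bounded. Bounded elements of $G$ change eigenvalues by bounded factors. Hence the eigenvalues of $\xi''$ are comparable to $\lambda_{k+1},\dots,\lambda_r$. The elements of $\Omega_j$ are comparable to $\xi_j$ in the order of the cone. Applying $\mathsf n_{-v(\xi_j)}$, we find that on $\Omega_j$
$$
C^{-1}\be'\le\xi'\le C\be',\qquad|\xi''|\le C\delta^2,\qquad|v-v(\xi_j)|\le C\delta.
$$

We decouple one column of $v$ at a time. For $i>k$ put
$$
V_i=V(\be'+c_i,1),\qquad E_i=\phi(\be'+c_i)E,
$$
and let $v_i$ be the component of $v$ in $V_i$. The subgroup $\cN_i=E_i\times V_i$ is the boundary of a symmetric Siegel domain of rank $k+1$, with the same $a$ and $b$. Its critical exponent is therefore at least $p_*$. In the notation of that domain, the projection of $\xi$ on $V_i$ is $n_{v_i}^*(\xi'+\la\xi'',c_i\ra c_i)$.

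The restriction of $f_j$ to a left coset of $\cN_i$ is a CR function with spectrum in the projection of $\Omega_j$. Apply Proposition \ref{cone} on each coset, and integrate over the cosets using Minkowski's inequality. This decouples the family according to the $\delta$-cube that contains $v_i(\xi_j)$. We do so for $i=k+1,\dots,r$ in turn. At a cost $C_\eps\delta^{-\eps}$, we are reduced to families on which $v=v_0+O(\delta)$.

The map $P(\be'+\delta^{-1}(\be-\be'))\,\mathsf n_{-v_0}$ sends such a family to one whose eigenvalues are comparable to $1,\dots,1,\lambda_{k+2}/\delta^2,\dots,\lambda_r/\delta^2$. Here $1$ occurs $k+1$ times, so the induction closes.

For the other values of $p$, choose bumps $\tilde\psi_j$ equal to $1$ on $\Omega_j$. Consider the operator $(g_j)\mapsto\sum g_j*k_{\tilde\psi_j}$, the sum being over $\dist(\xi_j,\be)\le M$. For $p=2$ and $p=p_*$ it maps $\ell^2(L^p)$ to $L^p$ with norm at most $C_\eps e^{\eps M}$. For $p=1$ and $p=\infty$ it maps $\ell^1(L^p)$ to $L^p$ with bounded norm. Interpolation gives the bound $C_\eps e^{\eps M}$ on $\ell^{s_p}(L^p)$. Summing over the shells $M-1\le\dist(\xi_j,\be)<M$ completes the proof.
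\end{proof}

\section{The weighted Bergman spaces}\label{S5}

The passage from decoupling to Theorem \ref{T1}, and the counterexamples, follow \cite{BBGR} and \cite{CP2}. We include the arguments.

\begin{lem}\label{schur}
Let $\nu>\varrho$, $0<\sigma<q_\nu$ and $c_0>0$. Then, for $a_j\ge0$,
$$
\int_\Omega\Big(\sum_je^{-c_0\la\xi_j,h\ra}a_j\Big)^\sigma\Delta(h)^\nu\,d^*h\le C\sum_j\Delta(\xi_j)^{-\nu}a_j^\sigma.
$$
\end{lem}

\begin{proof}
The generalized powers $\Delta_\bs$ satisfy \cite[\S VII.1]{FK}
\begin{align*}
\int_\Omega e^{-\la\xi,h\ra}\Delta_\bs(\xi)\,d^*\xi&=C\Delta_\bs(h^{-1})&&\text{if }s_i>(i-1)a/2,\\
\int_\Omega e^{-\la\xi,h\ra}\Delta_\bs(h^{-1})\,d^*h&=C\Delta_\bs(\xi)&&\text{if }s_i<-(r-i)a/2.
\end{align*}
If $\sigma\le1$, use subadditivity and the second formula. If $\sigma>1$, the hypotheses allow us to choose $\bs$ with
$$
(\sigma-1)(i-1)a/2<s_i<\nu-(r-i)a/2\qquad(1\le i\le r).
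$$
By H\"older's inequality and the first formula,
$$
\Big(\sum_je^{-c_0\la\xi_j,h\ra}a_j\Big)^\sigma\le C\Delta_\bs(h^{-1})\sum_je^{-c_0\la\xi_j,h\ra}\Delta_{-\bs}(\xi_j)\,a_j^\sigma.
$$
Now integrate, using the second formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $F=\cE f$ and $f_j=\psi_j(D)f$. For $h$ within distance $1$ of $\xi_j^{-1}$, the operator $\psi_j(D)e^{\la D,h\ra}$ has uniformly bounded norm. So $\|f_j\|_p\le C\|F_h\|_p$ for such $h$. Integrating and summing, we get, for all $p$ and $q$,
\begin{equation}\label{easy}
\|f\|_{\cB^{p,q}_\nu}\le C\|F\|_{A^{p,q}_\nu}.
\end{equation}

Assume that $q<s\,q_\nu$, where $s=s_p$. We have $\|e^{-\la D,h\ra}f_j\|_p\le Ce^{-c_0\la\xi_j,h\ra}\|f_j\|_p$ for some $c_0>0$. So Theorem \ref{T3} gives, with a smaller $c_0$,
$$
\|F_h\|_p^s\le C_\eps\sum_j\big(\Delta(h)\Delta(\xi_j)\big)^{-\eps}e^{-c_0\la\xi_j,h\ra}\|f_j\|_p^s.
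$$
This holds first for $h=\be$, and then for all $h$ by the action of $G$. Apply Lemma \ref{schur} with $\sigma=q/s$ and with $\nu-\eps\sigma$ in place of $\nu$, where $\eps$ is small. We obtain the converse of \eqref{easy}.

So $\cE$ is an isomorphism onto a closed subspace. Let $F\in A^{2,2}_\nu\cap A^{p,q}_\nu$. Then $F=\sum\cE f_j$ in $A^{2,2}_\nu$, and \eqref{easy} holds for these $f_j$. Hence the series converges in $A^{p,q}_\nu$ as well. By \S\ref{CR} the range of $\cE$ is dense, so it is all of $A^{p,q}_\nu$.

Conversely, suppose that $\cE$ is bounded. Take finitely many $f_j\in\cO^p(\Omega_j)$ with $|\xi_j|\le1$, and apply $\cE$ to $e^{\la D,\be\ra}\sum f_j$. The mean value inequality gives $\|F_\be\|_p\le C\|F\|_{A^{p,q}_\nu}$, so
\begin{equation}\label{nec}
\Big\|\sum f_j\Big\|_p^q\le C\sum\Delta(\xi_j)^{-\nu}\|f_j\|_p^q.
\end{equation}
Transport a fixed $k_\psi$ by $G$ to obtain Schwartz functions $g_j\in\cO^p(\Omega_j)$ with
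$$
g_j(0)=1,\qquad\|g_j\|_p=C\Delta(\xi_j)^{-(\varrho+1+b)/p}.
$$
We test \eqref{nec} in three ways. Each gives an inequality
$$
\|(a_j)\|_{\ell^s}\le C\|(\Delta(\xi_j)^{-\sigma}a_j)\|_{\ell^q}.
$$
\begin{itemize}
\item Take for $f_j$ widely separated translates of $a_jg_j/\|g_j\|_p$. This gives $s=p$ and $\sigma=\nu/q$.
\item Let $p\ge2$. Take for $f_j/a_j$ a sum, with random signs, of the translates of $g_j$ along a net adapted to $g_j$ that fills a huge ball. Khintchine's inequality gives $s=2$ and $\sigma=\nu/q$.
\item Take $f_j=a_jg_j$. The spectrum is bounded, so $|\sum f_j(0)|\le C\|\sum f_j\|_p$. This gives $s=1$ and $\sigma=\nu/q+(\varrho+1+b)/p$.
\end{itemize}
The series $\sum_{|\xi_j|\le1}\Delta(\xi_j)^\alpha$ converges only for $\alpha>\varrho$. So the converse of H\"older's inequality forces $\sigma>\varrho(1/s-1/q)$ in each case. Together, these conditions say that $q<s_pq_\nu$.
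\end{proof}

\section{The Bergman projection and final remarks}\label{S6}

\begin{proof}[Proof of Theorem \ref{T2}]
By \eqref{planch} and H\"older's inequality,
$$
|\la\cE f,\cE g\ra_{A^{2,2}_\nu}|\le C\|f\|_{\cB^{p,q}_\nu}\|g\|_{\cB^{p',q'}_\nu}\qquad(f,g\in\cB^{2,2}_\nu).
$$
Moreover, $\|f\|_{\cB^{p,q}_\nu}$ is comparable to the supremum of the left-hand side over $\|g\|_{\cB^{p',q'}_\nu}\le1$. To see this, take finite sums $g=\sum\Delta(\xi_j)^{-\nu}g_j*k_{\Delta^\nu\psi_j}$, with arbitrary $g_j\in L^2\cap L^{p'}$.

Suppose that both conditions hold. Let $F\in L^{2,2}_\nu\cap L^{p,q}_\nu$ and write $P_\nu F=\cE f$. Then $\la\cE f,\cE g\ra=\la F,\cE g\ra$. So Theorem \ref{T1} for $(p',q')$ gives $\|f\|_{\cB^{p,q}_\nu}\le C\|F\|_{L^{p,q}_\nu}$. Theorem \ref{T1} for $(p,q)$ then bounds $P_\nu F$.

Conversely, suppose that $P_\nu$ is bounded on $L^{p,q}_\nu$, and hence on $L^{p',q'}_\nu$. For Schwartz $f$ with compact spectrum in $\Omega$, and $F\in L^{2,2}_\nu\cap L^{p',q'}_\nu$, the inequality \eqref{easy} gives
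$$
|\la\cE f,F\ra|=|\la\cE f,P_\nu F\ra|\le C\|f\|_{\cB^{p,q}_\nu}\|F\|_{L^{p',q'}_\nu}.
$$
So \eqref{nec} holds for Schwartz functions, and $q<s_pq_\nu$. The same argument applies to $(p',q')$.

Finally, let $p=q\ge2$. The second condition is then automatic, and the first reads $p<\min(2q_\nu,\,q_\nu+p_*/2)$. This is the stated range.
\end{proof}

\begin{cor}
Let $\cD$ be an irreducible bounded symmetric domain of rank $r\ge2$, in its circular realization. Its Bergman projection $P_\cD$ is bounded on $L^p(\cD)$ if and only if
$$
\max(p,p')<3+\frac{2+\min(\varrho,b)}\varrho.
$$
\end{cor}

\begin{proof}
We use the transference argument of \cite{BB}; see also \cite{CP3}. Let $\cC:\cD\to\cU$ be a Cayley transform whose Jacobian is bounded above and below on a set $O\subset\cD$. By the transformation rule for Bergman kernels, $1_OP_\cD1_O$ is bounded on $L^p$ if and only if $1_{\cC(O)}P_{\varrho+1}1_{\cC(O)}$ is.

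We may take for $\cC(O)$ the intersection of $\cU$ with a ball about the origin. Dilating, we see that $P_{\varrho+1}$ is bounded whenever $P_\cD$ is.

For the converse, recall from \cite{Lo} that each point $\omega$ of the \v Silov boundary of $\cD$ defines a Cayley transform. Its Jacobian is a constant times a negative power of the generic norm $h(\cdot,\omega)$. For $z_1,z_2\in\overline\cD$, the polynomial $h(\cdot,z_1)h(\cdot,z_2)$ equals $1$ at the origin, so it does not vanish identically on the \v Silov boundary. Hence we can choose $\cC$ so that $O$ contains all points of $\cD$ near $z_1$ or $z_2$. By the compactness of $\overline\cD\times\overline\cD$, $P_\cD$ is bounded whenever $P_{\varrho+1}$ is. Now apply Theorem \ref{T2}.
\end{proof}

In rank one the range is $1<p<\infty$. For a product of domains it is the intersection of the ranges of the factors. So the corollary settles the question for all bounded symmetric domains.

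The weighted Dirichlet spaces of \cite{AMPS} are defined by a Bergman norm of a high derivative. Here the corresponding operator is $\Delta(D)^k$, which maps $\cB^{p,q}_\nu$ isomorphically onto $\cB^{p,q}_{\nu+kq}$. So Theorem \ref{T1} shows that, for large $k$, the norms $\|F\|_{A^{p,q}_\nu}$ and $\|\Delta(D)^kF\|_{A^{p,q}_{\nu+kq}}$ are equivalent on $A^{p,q}_\nu$ exactly when $q<s_pq_\nu$.

We have not treated generalized power weights, or homogeneous Siegel domains that are not symmetric. Step 4 in the proof of Lemma \ref{zpart} uses the precise form of the commutator, and we do not know the critical exponent in that generality.

\end{document}
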